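\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\I}{{\mathbf 1}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\BX}{{\mathbb X}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\tl}{\tilde\lambda}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}

\title{On the uniqueness of Gibbs distributions of polydisperse hard discs at all activities}
\author{Claude}
\date{Autonomous unpublished manuscript}
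\maketitle

\begin{abstract}
\noindent
We prove that planar hard discs whose radii have a non-increasing density admit exactly one Gibbs distribution at every activity, and that this distribution decorrelates exponentially fast. Uniform and exponential radii are included, and no moment is required. The proof represents the discs as the outermost members of a gas of non-crossing circles, whose Mayer function we diagonalize with Bessel functions. Under a stronger assumption on the radii the result holds in every dimension.
\end{abstract}

\section{Introduction}\label{sintro}

Let $d\ge2$ and $\BX:=\R^d\times(0,\infty)$. A point $u=(x,r)\in\BX$ stands for the open ball $B_u$ with centre $x$ and radius $r$. Throughout the paper, $q\colon(0,\infty)\to[0,\infty)$ is a function such that
\begin{align}\label{eq}
q\text{ is non-increasing}\qquad\text{and}\qquad 0<\int_0^1q(r)\dd r<\infty .
\end{align}
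The main case is that of a probability density. Given an {\em activity} $\gamma>0$, we consider the reference measure and the hard core pair potential
\begin{align*}
\mathrm{d}\lambda(x,r):=\gamma\,q(r)\dd x\dd r,\qquad v(u,w):=\infty\cdot\I\{B_u\cap B_w\ne\varnothing\}.
\end{align*}
A Gibbs process for $(v,\lambda)$ is the infinite volume version of a Poisson process of balls conditioned on the absence of overlaps; see Subsection \ref{subGibbs}. We write $\mathcal G(v,\lambda)$ for the set of distributions of such processes.

Betsch and Last \cite{BL23} showed that a non-negative pair potential has only one Gibbs distribution if an associated Poisson-driven random connection model does not percolate. They also recall the common belief that, in many models, uniqueness fails at all sufficiently large activities. Hard particles are the standard candidates for such behaviour. Our main result shows that it does not occur for hard discs with some of the most common radius distributions.

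\begin{theorem}\label{t1}
Let $d=2$ and assume \eqref{eq}. Then $|\mathcal G(v,\lambda)|=1$ for every $\gamma>0$.
\end{theorem}

In higher dimensions we need more mass on small radii. The next theorem applies, for example, to gamma distributed radii with a sufficiently small shape parameter.

\begin{theorem}\label{t2}
Let $d\ge3$ and $\alpha:=2^{-d-1}/d$. Assume, in addition to \eqref{eq}, that $r\mapsto r^{1-\alpha}q(r)$ is non-increasing. Then $|\mathcal G(v,\lambda)|=1$ for every $\gamma>0$.
\end{theorem}

In both cases the correlation length is finite at every activity, however heavy the tail of $q$ may be.

\begin{theorem}\label{t3}
Let $\eta$ be a Gibbs process as in Theorem \ref{t1} or Theorem \ref{t2}. There are $c,\xi>0$, depending only on $(d,q,\gamma)$, with the following property. If $K,K'\subset\R^d$ are non-empty bounded Borel sets, and the events $E$ and $E'$ are determined by the balls of $\eta$ that meet $K$ and $K'$, respectively, then
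\begin{align*}
|\BP(E\cap E')-\BP(E)\BP(E')|\le c\,(1+\diam K)^{d/2}(1+\diam K')^{d/2}\,e^{-\xi\dist(K,K')}.
\end{align*}
\end{theorem}

To our knowledge these are the first models of hard balls in $\R^d$, $d\ge 2$, for which uniqueness is proved at all activities. For the present model, cluster expansions \cite{Jansen19} and disagreement percolation \cite{HTH19,BL23} cover at most a bounded interval of activities. If $\int r^dq(r)\dd r=\infty$, the criterion of \cite{BL23} covers no activity at all. The recursive method of \cite{MP23} also needs a bound on the activity.

Repulsive gases without any phase transition were found only recently. Kondratiev, Kuna and Ohlerich \cite{KKO13} derived a spectral gap for the birth--death dynamics from a lower bound on the Mayer function $1-e^{-v}$, viewed as an integral kernel. G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJMPPS26} showed that this condition implies uniqueness for exponentially decaying repulsive potentials. They obtain all activities if the Mayer function is positive definite, but they also prove that this is incompatible with a hard core. Gamarnik and Ramanan \cite{GR19} proved uniqueness at all parameter values for a related model on regular trees, in which every vertex carries a continuous size. In that model the positions are fixed.

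Our proof has three steps. First we replace the hard balls by a different Gibbs process, in which spheres may be nested but may not cross. The activity of a ball is divided by the partition function of its interior, and the outermost balls of the new process then have exactly the original distribution. This device is familiar from the passage between external contours and contour gases in Pirogov--Sinai theory \cite[Chapter 7]{FV17}. Effective activities of the same form were used by Jansen \cite{Jansen20} for a hierarchical mixture of cubes, where no crossing can occur; see also \cite{JT20} for renormalized activities in colloids. Second, we show that the gas of non-crossing circles satisfies the condition of \cite{KKO13} as soon as its activity is bounded by $\theta r^{-3}$ for some $\theta<3/(2\pi)$. Third, we show that the reduced activity obeys such a bound for every $\gamma$. This comes down to the fact that two random discs inside a disc are disjoint with probability greater than $1/2$.

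The passage from the condition of \cite{KKO13} to uniqueness is in the spirit of \cite{GJMPPS26}, and we use exponential weights as in the Combes--Thomas argument of Chan \cite{Chan26}. Since our marks are unbounded, we include a complete proof of this part. Our results do not apply to balls of equal size, and we have not been able to treat uniform radii for $d=3$; see Section \ref{scomments}.

\section{Preliminaries}\label{sprelim}

\subsection{Gibbs processes}\label{subGibbs}

A subset of $\BX$ is called bounded if it is bounded in $\R^{d+1}$. Let $\bN$ be the space of counting measures on $\BX$ that are finite on bounded sets, with the usual $\sigma$-field. The restriction of a measure $\mu$ to a set $D$ is denoted by $\mu_D$.

Let $\phi\colon\BX^2\to\{0,1\}$ be measurable and symmetric, and put
\begin{align*}
\kappa_\phi(u,\mu):=\prod_{w\in\mu}(1-\phi(u,w)),\qquad u\in\BX,\ \mu\in\bN .
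\end{align*}
Let $\nu$ be a diffuse measure on $\BX$ that is finite on bounded sets. A point process $\eta$ is a {\em Gibbs process} for the potential $\infty\cdot\phi$ and the reference measure $\nu$ if the {\em GNZ equation}
\begin{align}\label{eGNZ}
\BE\int f(u,\eta)\dd\eta(u)=\BE\int f(u,\eta+\delta_u)\,\kappa_\phi(u,\eta)\dd\nu(u)
\end{align}
holds for all measurable $f\ge0$. Such a process is simple, and almost surely $\phi(u,w)=0$ for all distinct $u,w\in\eta$.

If $\nu$ is finite, we define the {\em partition function}
\begin{align*}
Z_\phi(\nu):=\sum_{n=0}^\infty\frac1{n!}\int\prod_{i<j}(1-\phi(u_i,u_j))\dd\nu^n(u_1,\dots,u_n)\in[1,e^{\nu(\BX)}].
\end{align*}
We let $\rP^\phi_\nu$ be the distribution of a Poisson process with intensity measure $\nu$, conditioned on $\phi(u,w)=0$ for all pairs of distinct points. It satisfies \eqref{eGNZ}, and its total mass has all moments. We also use the {\em DLR equations} \cite{NZ79}: if $\eta$ satisfies \eqref{eGNZ} and $W$ is a bounded Borel set, then the conditional distribution of $\eta_W$ given $\eta_{W^c}$ is
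\begin{align}\label{eDLR}
\rP^\phi_{\nu_D},\qquad\text{where }D=\{u\in W:\kappa_\phi(u,\eta_{W^c})=1\}.
\end{align}

\subsection{Nested and crossing balls}\label{subnest}

For $u=(x,r)$ and $w=(y,s)$ define
\begin{align*}
\varphi(u,w):=\I\{|x-y|<r+s\},\qquad \chi(u,w):=\I\{|r-s|<|x-y|<r+s\}.
\end{align*}
Then $v=\infty\cdot\varphi$. We say that $u$ and $w$ {\em cross} if $\chi(u,w)=1$. Two balls that do not cross are either disjoint or nested.

Let $I_u:=\{w\in\BX:B_w\subset B_u\}$. A Borel set $D\subset\BX$ is {\em hereditary} if $I_u\subset D$ for all $u\in D$. For a finite simple $\mu\in\bN$ we let $\max\mu$ consist of those balls of $\mu$ that are not contained in another ball of $\mu$.

Write $\omega_d$ for the volume of the unit ball. The quantities
\begin{align}\label{eAZ}
A(r):=\lambda(I_{(x,r)})=\gamma\omega_d\int_0^r(r-s)^dq(s)\dd s,\qquad Z(r):=Z_\varphi\big(\lambda_{I_{(x,r)}}\big)
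\end{align}
do not depend on $x$. The {\em reduced activity} and the corresponding measure are
\begin{align*}
a(r):=\frac{\gamma q(r)}{Z(r)},\qquad \mathrm{d}\tl(x,r):=a(r)\dd x\dd r .
\end{align*}

The set of $y$ for which $(y,s)$ crosses $(x,r)$ has volume
\begin{align*}
m(r,s):=\omega_d\big((r+s)^d-|r-s|^d\big).
\end{align*}
Let $b\colon(0,\infty)^2\to[0,\infty)$ be measurable and $f\in L^2(\tl)$. Young's inequality in the centres, followed by the Cauchy--Schwarz inequality in the radii, gives
\begin{align}\label{ekernel}
\int b(r,s)\chi(u,w)|f(u)f(w)|\dd\tl^2(u,w)\le\Big(\iint b(r,s)^2m(r,s)^2a(r)a(s)\dd r\dd s\Big)^{1/2}\int f^2\dd\tl .
\end{align}

\section{Proof of Theorem \ref{t1}}\label{sproof}

Only Lemma \ref{lspec} below is restricted to the plane. We begin with the representation of hard balls by non-crossing spheres.

\begin{lemma}\label{lnest}
Let $D$ be bounded and hereditary, and let $\zeta$ have distribution $\rP^\chi_{\tl_D}$. Then $\max\zeta$ has distribution $\rP^\varphi_{\lambda_D}$.
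\end{lemma}

\begin{proof}
Put $\tilde Z(r):=Z_\chi(\tl_{I_{(0,r)}})$ and $h(x,r):=\tilde Z(r)/Z(r)$. A configuration in $D$ without crossings is the same thing as a family $u_1,\dots,u_n\in D$ of pairwise disjoint balls, namely its maximal elements, together with a configuration without crossings in each set $I_{u_i}\setminus\{u_i\}$. Here we use that $I_{u_i}\subset D$, and that balls from different sets $I_{u_i}$ are disjoint. Integrating out the inner configurations gives, for measurable $f\ge0$,
\begin{align}\label{edecomp}
Z_\chi(\tl_D)\,\BE f(\max\zeta)=\sum_{n=0}^\infty\frac1{n!}\int_{D^n}f\Big(\sum_{i=1}^n\delta_{u_i}\Big)\prod_{i<j}(1-\varphi(u_i,u_j))\prod_{i=1}^nh(u_i)\dd\lambda^n(u_1,\dots,u_n).
\end{align}
It therefore suffices to prove that $h\equiv1$.

Fix $R>0$ and put $M:=e^{A(R)}$. For radii in $(0,R]$ we have $Z,\tilde Z\in[1,M]$, so $h\le M$ and
\begin{align*}
\Big|\prod_{i=1}^nh(u_i)-1\Big|\le M^{n-1}\sum_{i=1}^n|h(u_i)-1|.
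\end{align*}
Apply \eqref{edecomp} with $f\equiv1$ and $D=I_{(0,r)}$, where $r\le R$, and subtract the series for $Z(r)$. This yields
\begin{align*}
|\tilde Z(r)-Z(r)|\le e^{MA(R)}\int_{I_{(0,r)}}|h-1|\dd\lambda\le e^{MA(R)}\gamma\omega_dR^d\int_0^r|\tilde Z(s)-Z(s)|\,q(s)\dd s .
\end{align*}
Since $q$ is integrable on $(0,R]$, Gronwall's lemma shows that $\tilde Z=Z$ on $(0,R]$.
\end{proof}

The reduced activity is small because $Z$ is large. We need the following two bounds.

\begin{lemma}\label{lZ}
For all $r>0$,
\begin{align}\label{eZ}
Z(r)\ge1+A(r)+\frac{21}{80}A(r)^2 .
\end{align}
Moreover, $\int_0^\infty e^{tr}a(r)\dd r<\infty$ for every $t\ge0$.
\end{lemma}

\begin{proof}
The first three terms of the series for $Z(r)$ are $1+A(r)+\frac12(1-p)A(r)^2$. Here $p$ is the probability that two independent balls, drawn from the normalized restriction of $\lambda$ to $I_{(0,r)}$, overlap. We show that $p\le19/40$.

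After scaling by $1/r$, such a ball has the form $((1-S)Y,S)$. The point $Y$ is uniform in the unit ball, and $S$ is independent of $Y$, with a density on $(0,1)$ proportional to $q(rs)(1-s)^d$. As $q$ is non-increasing, $S$ is stochastically smaller than a variable with density $(d+1)(1-s)^d$. For fixed $Y$, the ball $((1-s)Y,s)$ increases with $s$ in the sense of inclusion, because its centre moves with speed $|Y|\le1$. So it is enough to bound $p$ when $S$ has the density $(d+1)(1-s)^d$.

Suppose that the two radii are $t\le s$. The centre of the smaller ball is uniform in a ball of radius $1-t$, so an overlap has conditional probability at most $(s+t)^d/(1-t)^d$. We use this bound for $s\le1/2$, and the bound $1$ otherwise. Since $\BP(S>1/2)=2^{-d-1}$, we obtain
\begin{align*}
p&\le2(d+1)^2\int_0^{1/2}(1-s)^d\int_0^s(s+t)^d\dd t\dd s+1-(1-2^{-d-1})^2\\
&=2(d+1)(2^{d+1}-1)\int_0^{1/2}s^{d+1}(1-s)^d\dd s+1-(1-2^{-d-1})^2 .
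\end{align*}
For $d=2$ the right-hand side equals
\begin{align*}
42\cdot\frac{11}{1920}+\frac{15}{64}=\frac{19}{40}.
\end{align*}
For $d\ge3$ we use $s(1-s)\le1/4$ and get $p\le(d+1)2^{-d-1}+2^{-d}\le3/8$. This proves \eqref{eZ}.

There is $c_d>0$ such that every ball of radius $r\ge1$ contains at least $c_dr^d$ disjoint unit balls. Counting only configurations inside these unit balls gives $Z(r)\ge Z(1)^{c_dr^d}$. Since $Z(1)>1$, $d\ge2$, and $q$ is bounded on $[1,\infty)$, the second assertion follows.
\end{proof}

We now consider the condition of \cite{KKO13} for the gas of non-crossing spheres. It requires the existence of $\delta\in(0,1)$ such that
\begin{align}\label{eS}
\int\chi(u,w)f(u)f(w)\dd\tl^2(u,w)\ge-(1-\delta)\int f^2\dd\tl
\end{align}
for all bounded measurable $f\colon\BX\to\R$ with bounded support.

\begin{lemma}\label{lspec}
Let $d=2$. Then \eqref{eS} holds for every $\gamma>0$, with $1-\delta=2/(1+\sqrt{21/20})$.
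\end{lemma}

\begin{proof}
We use two classical facts on the Bessel functions $J_n$; see \cite[Sections 11.2 and 13.4--13.42]{Watson}. The first is Neumann's addition formula
\begin{align*}
J_0\big(k\sqrt{r^2+s^2-2rs\cos\vartheta}\big)=J_0(kr)J_0(ks)+2\sum_{n=1}^\infty J_n(kr)J_n(ks)\cos n\vartheta ,
\end{align*}
which converges uniformly in $\vartheta$. The second is the orthogonality relation
\begin{align}\label{eorth}
\int_0^\infty J_{2j}(t)J_{2l}(t)\frac{\mathrm{d}t}{t}=\frac{\I\{j=l\}}{4j},\qquad j,l\ge1 .
\end{align}

Fix $r,s>0$. The Fourier transform of $y\mapsto\chi((0,r),(y,s))$ at a frequency of length $k$ is
\begin{align*}
\hat\chi_k(r,s)=2\pi\int_{|r-s|}^{r+s}J_0(k\rho)\,\rho\dd\rho=2\pi rs\int_0^\pi J_0\big(k\sqrt{r^2+s^2-2rs\cos\vartheta}\big)\sin\vartheta\dd\vartheta .
\end{align*}
The integral $\int_0^\pi\cos n\vartheta\sin\vartheta\dd\vartheta$ vanishes for odd $n$ and equals $2/(1-n^2)$ for even $n$. Hence
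\begin{align}\label{eFourier}
\hat\chi_k(r,s)=4\pi rs\bigg(J_0(kr)J_0(ks)-2\sum_{j=1}^\infty\frac{J_{2j}(kr)J_{2j}(ks)}{4j^2-1}\bigg).
\end{align}

Put $M:=\sup_{r>0}r^3a(r)$. Let $k>0$, let $g\colon(0,\infty)\to\mathbb C$ be bounded and measurable with bounded support, and define
\begin{align*}
c_j:=\int_0^\infty J_{2j}(kr)\,r^2a(r)g(r)\,\frac{\mathrm{d}r}{r},\qquad j\ge0 .
\end{align*}
By \eqref{eorth} and Bessel's inequality in $L^2(\mathrm{d}r/r)$,
\begin{align*}
\sum_{j=1}^\infty4j|c_j|^2\le\int r^3a(r)^2|g(r)|^2\dd r\le M\int|g|^2a\dd r .
\end{align*}
Since $4j(4j^2-1)\ge12$ for $j\ge1$, formula \eqref{eFourier} gives
\begin{align*}
\iint\hat\chi_k(r,s)g(r)\overline{g(s)}a(r)a(s)\dd r\dd s=4\pi|c_0|^2-8\pi\sum_{j=1}^\infty\frac{|c_j|^2}{4j^2-1}\ge-\frac{2\pi M}{3}\int|g|^2a\dd r .
\end{align*}
Take for $g(r)$ the Fourier transform of $f(\cdot,r)$ at a given frequency, and integrate over the frequency. Plancherel's theorem then yields \eqref{eS} with $2\pi M/3$ in place of $1-\delta$.

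It remains to bound $M$. The monotonicity of $q$ and \eqref{eAZ} give $A(r)\ge\pi\gamma q(r)r^3/3$. By \eqref{eZ} and the inequality of arithmetic and geometric means, $Z(r)\ge(1+\sqrt{21/20})A(r)$. Therefore
\begin{align*}
\frac{2\pi}{3}\,r^3a(r)\le\frac{2A(r)}{Z(r)}\le\frac{2}{1+\sqrt{21/20}}<1 .
\end{align*}
\end{proof}

For the rest of this section, $d\ge2$ is arbitrary and we assume \eqref{eS}. By Lemma \ref{lZ} and dominated convergence we can fix $\xi>0$ such that
\begin{align}\label{exi}
\iint\big(\cosh(\xi(r+s))-1\big)^2m(r,s)^2a(r)a(s)\dd r\dd s\le\frac{\delta^2}{4}.
\end{align}
We abbreviate $\kappa:=\kappa_\chi$, and for $F\colon\bN\to\R$ we write $\nabla_uF(\mu):=F(\mu+\delta_u)-F(\mu)$. A function on $\R^d$ is regarded as a function on $\BX$ that ignores the radius.

\begin{lemma}\label{lcov}
Let $\theta\colon\BX\to[0,1]$ be measurable with bounded support, let $\nu:=\theta\tl$, and let $\zeta$ have distribution $\rP^\chi_\nu$. For measurable $G\colon\BX\times\bN\to\R$ put
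\begin{align*}
\|G\|_\nu^2:=\BE\int\kappa(u,\zeta)G(u,\zeta)^2\dd\nu(u).
\end{align*}
Let $\psi\colon\R^d\to\R$ be $1$-Lipschitz. Let $F,H\colon\bN\to\R$ be measurable, where $F$ is bounded and $|H(\mu)|\le C(1+\mu(\BX))$ for some $C$. Then
\begin{align*}
|\Cov(F(\zeta),H(\zeta))|\le\frac2\delta\,\|e^{\xi\psi}\nabla F\|_\nu\,\|e^{-\xi\psi}\nabla H\|_\nu .
\end{align*}
\end{lemma}

\begin{proof}
Consider the birth--death process on finite configurations without crossings that has the generator
\begin{align*}
L_\nu F(\mu):=\int\kappa(w,\mu)\nabla_wF(\mu)\dd\nu(w)-\sum_{w\in\mu}\nabla_wF(\mu-\delta_w).
\end{align*}
Balls are proposed at rate $\nu$, have independent standard exponential lifetimes, and are accepted if they cross no ball that is present. By \eqref{eGNZ},
\begin{align}\label{eparts}
\BE[H(\zeta)L_\nu F(\zeta)]=-\BE\int\kappa(u,\zeta)\nabla_uF(\zeta)\nabla_uH(\zeta)\dd\nu(u).
\end{align}

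Let $F_t(\mu)$ be the expectation of $F$ at time $t$ for the process started in $\mu$. Then $|F_t|\le\|F\|_\infty$, $\partial_tF_t=L_\nu F_t$, and $|L_\nu F_t(\mu)|\le2\|F\|_\infty(\nu(\BX)+\mu(\BX))$. These bounds justify all differentiations under the integral below. By \eqref{eparts} with $H\equiv1$, the expectation $\BE F_t(\zeta)$ does not depend on $t$. Two copies of the process that use the same proposals and lifetimes are both empty at some finite time, and they agree from then on. Consequently $F_t(\mu)\to\BE F(\zeta)$ as $t\to\infty$ for every $\mu$. With $G_t(u,\mu):=\nabla_uF_t(\mu)$, equation \eqref{eparts} now gives
\begin{align}\label{ecovrep}
\Cov(F(\zeta),H(\zeta))=\int_0^\infty\BE\int\kappa(u,\zeta)G_t(u,\zeta)\nabla_uH(\zeta)\dd\nu(u)\dd t .
\end{align}

Let $\nu^u:=(1-\chi(u,\cdot))\nu$. If $\kappa(u,\mu)=1$, we can subtract $L_\nu F_t(\mu)$ from $L_\nu F_t(\mu+\delta_u)$. Using $\kappa(w,\mu+\delta_u)=\kappa(w,\mu)(1-\chi(u,w))$, we find
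\begin{align}\label{ecomm}
\partial_tG_t(u,\mu)=\big(L_{\nu^u}G_t(u,\cdot)\big)(\mu)-G_t(u,\mu)-\int\chi(u,w)\kappa(w,\mu)G_t(w,\mu)\dd\nu(w).
\end{align}
The measure $\kappa(u,\cdot)\rP^\chi_\nu$ is a multiple of $\rP^\chi_{\nu^u}$. Thus \eqref{eparts}, applied to $\nu^u$, shows that
\begin{align*}
\BE\big[\kappa(u,\zeta)G_t(u,\zeta)\big(L_{\nu^u}G_t(u,\cdot)\big)(\zeta)\big]\le0 .
\end{align*}

Put $f_t(u):=e^{\xi\psi(u)}\kappa(u,\zeta)G_t(u,\zeta)$. Multiply \eqref{ecomm} by $e^{2\xi\psi(u)}\kappa(u,\mu)G_t(u,\mu)$ and integrate. Since $\kappa^2=\kappa$, symmetrizing the last term gives
\begin{align*}
\frac12\frac{\mathrm{d}}{\mathrm{d}t}\|e^{\xi\psi}G_t\|_\nu^2\le-\BE\bigg[\int f_t^2\dd\nu+\int\cosh\big(\xi(\psi(u)-\psi(w))\big)\chi(u,w)f_t(u)f_t(w)\dd\nu^2(u,w)\bigg].
\end{align*}
Write $\cosh=1+(\cosh-1)$, and note that $|\psi(u)-\psi(w)|\le r+s$ if $\chi(u,w)=1$. We apply \eqref{eS} to the first part and \eqref{ekernel}, \eqref{exi} to the second, each time with the function $\theta f_t$. As $\int(\theta f_t)^2\dd\tl\le\int f_t^2\dd\nu$, the double integral is at least $-(1-\delta/2)\int f_t^2\dd\nu$. Therefore
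\begin{align*}
\|e^{\xi\psi}G_t\|_\nu\le e^{-\delta t/2}\|e^{\xi\psi}\nabla F\|_\nu .
\end{align*}
The lemma follows from \eqref{ecovrep} and the Cauchy--Schwarz inequality.
\end{proof}

Next we return to hard balls. For a non-empty bounded Borel set $K\subset\R^d$ let
\begin{align*}
S_K:=\{u\in\BX:B_u\cap K\ne\varnothing\},\qquad\psi_K:=\dist(\cdot,K),\qquad c_K:=\int_{S_K}e^{2\xi r}\dd\tl(x,r).
\end{align*}
For $(x,r)\in S_K$ we have $\psi_K(x)<r$. Lemma \ref{lZ} therefore implies that
\begin{align}\label{ecK}
c_K\le c'(1+\diam K)^d\qquad\text{and}\qquad\int e^{-2\xi\psi_K}\dd\tl<\infty,
\end{align}
where $c'$ does not depend on $K$.

Suppose that the measurable set $E\subset\bN$ is {\em determined by $S_K$}, which means that $\I_E(\mu)=\I_E(\mu_{S_K})$ for all $\mu$. Put $F_E(\mu):=\I_E(\max\mu)$. A ball that contains a ball of $S_K$ belongs to $S_K$, so $F_E(\mu)$ depends only on $\mu_{S_K}$. Hence
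\begin{align}\label{elocal}
|\nabla_uF_E|\le\I_{S_K}(u)\qquad\text{and}\qquad\|e^{\xi\psi_K}\nabla F_E\|_\nu^2\le c_K
\end{align}
for every $\nu$ as in Lemma \ref{lcov}.

\begin{lemma}\label{ltv}
Let $D\subset D'$ be bounded and hereditary, and let $E$ be determined by $S_K$. Then
\begin{align*}
\big|\rP^\varphi_{\lambda_D}(E)-\rP^\varphi_{\lambda_{D'}}(E)\big|\le\frac4\delta\Big(c_K\int_{D'\setminus D}e^{-2\xi\psi_K}\dd\tl\Big)^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
For $t\in[0,1]$ let $\nu_t:=\tl_D+t\,\tl_{D'\setminus D}$, let $\zeta_t$ have distribution $\rP^\chi_{\nu_t}$, and put $g(t):=\BE F_E(\zeta_t)$. By Lemma \ref{lnest} we have to bound $|g(1)-g(0)|$. The function $g$ is a quotient of two power series. It is continuous on $[0,1]$, and for $t>0$ we have
\begin{align*}
g'(t)=t^{-1}\Cov(F_E(\zeta_t),H(\zeta_t)),\qquad H(\mu):=\mu(D'\setminus D).
\end{align*}
Since $\nabla_uH=\I_{D'\setminus D}(u)$, Lemma \ref{lcov} and \eqref{elocal} give
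\begin{align*}
|g'(t)|\le\frac{2}{\delta t}\Big(c_K\,t\int_{D'\setminus D}e^{-2\xi\psi_K}\dd\tl\Big)^{1/2}.
\end{align*}
Integration over $t$ completes the proof.
\end{proof}

\begin{proposition}\label{pmain}
If \eqref{eS} holds, then $|\mathcal G(v,\lambda)|=1$, and the Gibbs process satisfies the inequality of Theorem \ref{t3}.
\end{proposition}

\begin{proof}
The sets $W_n:=I_{(0,n)}$ are bounded and hereditary, and they increase to $\BX$. Put $\rP_n:=\rP^\varphi_{\lambda_{W_n}}$ and $S_l:=S_{B_{(0,l)}}$. Then $W_l\subset S_l$, and every bounded subset of $\BX$ lies in some $S_l$.

{\em Existence.} By Lemma \ref{ltv} and \eqref{ecK}, the distribution of $\mu_{S_l}$ under $\rP_n$ converges in total variation as $n\to\infty$, for each fixed $l$. The limits are consistent and are concentrated on finite configurations. Kolmogorov's extension theorem thus provides a point process with these marginals. We denote its distribution by $\rP_\infty$.

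Let $f\ge0$ be bounded and measurable. Suppose that $f(u,\mu)$ depends on $\mu$ only through $\mu_{S_l}$, and that it vanishes if $u\notin W_l$ or $\mu(W_l)>N$. Every ball that overlaps a ball of $W_l$ lies in $S_l$. So both sides of \eqref{eGNZ}, with $\phi=\varphi$ and $\nu=\lambda$, are expectations of bounded functions of $\mu_{S_l}$. They agree under $\rP_n$ for $n\ge l$, and hence under $\rP_\infty$. Letting $N\to\infty$ and using a monotone class argument, we obtain $\rP_\infty\in\mathcal G(v,\lambda)$.

{\em Uniqueness.} Let $\eta$ be any Gibbs process for $(v,\lambda)$. Its balls are almost surely disjoint, and we claim that only finitely many of them meet a given bounded subset of $\R^d$. Those of radius less than $1$ lie in a bounded subset of $\BX$. Each of the others contains a unit ball within distance $2$ of the given set, and these unit balls are disjoint. This proves the claim.

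Define the random sets
\begin{align*}
D_n:=\{u\in W_n:\kappa_\varphi(u,\eta_{W_n^c})=1\}.
\end{align*}
They are hereditary. By the claim, almost surely every $u\in\BX$ belongs to $D_n$ for all sufficiently large $n$. Let $E$ be determined by the restriction to $W_l$, and put $K:=B_{(0,l)}$. For $n\ge l$, \eqref{eDLR} and Lemma \ref{ltv} yield
\begin{align*}
|\BP(\eta\in E)-\rP_n(E)|\le\frac4\delta\,\BE\Big[\Big(c_K\int_{W_n\setminus D_n}e^{-2\xi\psi_K}\dd\tl\Big)^{1/2}\Big].
\end{align*}
The right-hand side tends to $0$ by \eqref{ecK} and dominated convergence. Thus $\BP(\eta\in E)=\rP_\infty(E)$. As $l$ is arbitrary, $\eta$ has distribution $\rP_\infty$.

{\em Decorrelation.} Let $E$ and $E'$ be determined by $S_K$ and $S_{K'}$. For $(x,r)\in S_{K'}$ we have $\psi_K(x)\ge\dist(K,K')-r$. So \eqref{elocal} gives, with $\nu:=\tl_{W_n}$,
\begin{align*}
\|e^{-\xi\psi_K}\nabla F_{E'}\|_\nu^2\le c_{K'}e^{-2\xi\dist(K,K')} .
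\end{align*}
By Lemmas \ref{lnest} and \ref{lcov},
\begin{align*}
|\rP_n(E\cap E')-\rP_n(E)\rP_n(E')|\le\frac2\delta\sqrt{c_Kc_{K'}}\;e^{-\xi\dist(K,K')} .
\end{align*}
Now let $n\to\infty$ and use \eqref{ecK}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}]
Condition \eqref{eS} holds by Lemma \ref{lspec} in the situation of Theorem \ref{t1}, and by Lemma \ref{lhigh} in the situation of Theorem \ref{t2}. All three theorems therefore follow from Proposition \ref{pmain}.
\end{proof}

\section{Comments and examples}\label{scomments}

\begin{example}\rm
Theorem \ref{t1} covers radii that are uniform on an interval $(0,R)$, exponential or half-normal. The associated random connection model is the intersection graph of a Boolean model. It percolates for large $\gamma$, so the percolation threshold is finite while uniqueness never fails. For $q(r)=(1+r)^{-2}$ every vertex of this graph has infinite degree at every activity, and the theorem still applies. We may also take $q\equiv1$, which gives the planar version of the infinitely polydisperse fluid studied by Kofke and Glandt \cite{KG89}.
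\end{example}

\begin{remark}\rm
By Lemma \ref{lnest} and \eqref{eGNZ}, the intensity measure of the Gibbs process is at most $\tl$. Let $d=2$ and $q=\I_{(0,1)}$. Then $A(r)=\pi\gamma r^3/3$ for $r\le1$, and \eqref{eZ} gives $a(r)\le\gamma(1+\pi\gamma r^3/6)^{-2}$. Thus discs much larger than $\gamma^{-1/3}$ are suppressed. The system responds to a growing activity by using smaller discs, and this is why the theorem does not conflict with the freezing of equal discs.

The reduction to non-crossing circles does not make the model perturbative, however. In this example $m(r,s)=4\pi rs$, and the bound $Z\le e^A$ shows that the mean degree operator of the crossing graph has norm
\begin{align*}
4\pi\int r^2a(r)\dd r\ge4\big(1-e^{-\pi\gamma/3}\big).
\end{align*}
A branching bound would require this number to be less than $1$. The signs in \eqref{eFourier} are therefore essential to our argument.
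\end{remark}

\begin{remark}\rm
In the plane, the monotonicity of $q$ is used only to verify that
\begin{align*}
\sup_{r>0}\frac{\gamma\,r^3q(r)}{Z(r)}<\frac{3}{2\pi}.
\end{align*}
The same proof shows that this inequality implies uniqueness for every $q\ge0$ that is bounded on $[1,\infty)$ and has a positive finite integral over $(0,1)$. The weight $r^{-3}\dd x\dd r$ is the M\"obius invariant measure on circles, and crossing is a M\"obius invariant relation. This symmetry lies behind the exact diagonalization in \eqref{eorth} and \eqref{eFourier}.
\end{remark}

\begin{remark}\rm
The constant $\alpha$ in Theorem \ref{t2} is not optimized, and its proof uses no cancellations. We do not know whether Theorem \ref{t1} remains true for $d=3$. By Proposition \ref{pmain} it would be enough to verify \eqref{eS} in that case. We have also not addressed the analyticity of the pressure.
\end{remark}

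\appendix

\section{The spectral condition in higher dimensions}\label{shigh}

\begin{lemma}\label{lhigh}
Under the assumptions of Theorem \ref{t2}, condition \eqref{eS} holds for every $\gamma>0$, with $1-\delta=2^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{ekernel} it suffices to show that
\begin{align*}
T:=\iint m(r,s)^2a(r)a(s)\dd r\dd s\le\frac12 .
\end{align*}
For $s\le r$ we have $q(s)\ge q(r)(r/s)^{1-\alpha}$. Differentiating \eqref{eAZ} therefore gives
\begin{align*}
A'(r)\ge\gamma\omega_d\,q(r)r^d\cdot d\int_0^1t^{\alpha-1}(1-t)^{d-1}\dd t=\gamma\omega_d\,q(r)r^d\,\frac{d!}{\alpha(\alpha+1)\cdots(\alpha+d-1)}\ge\frac{\gamma\omega_d\,q(r)r^d}{\alpha}.
\end{align*}
Since \eqref{eZ} implies $Z\ge(1+A/2)^2$, it follows that
\begin{align}\label{eAprime}
\omega_dr^da(r)\le\frac{\alpha A'(r)}{(1+A(r)/2)^2}.
\end{align}

The polynomial $(1+t)^d-(1-t)^d$ is convex on $[0,1]$ and vanishes at $0$, so it is at most $2^dt$ there. Hence $m(r,s)\le2^d\omega_dr^{d-1}s$ for $s\le r$. Moreover, $A(r)/r^d$ is non-decreasing by \eqref{eAZ}. With $\beta:=(d-2)/d$ we obtain, for $s\le r$,
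\begin{align*}
m(r,s)^2\le4^d\Big(\frac rs\Big)^{d-2}\omega_dr^d\,\omega_ds^d\le4^d\Big(\frac{A(r)}{A(s)}\Big)^{\beta}\omega_dr^d\,\omega_ds^d .
\end{align*}
We combine this with \eqref{eAprime} and change variables from $r,s$ to $A(r),A(s)$. The result is
\begin{align*}
T\le2\cdot4^d\alpha^2\int_0^\infty\frac{t^{\beta}\dd t}{(1+t/2)^2}\int_0^\infty\frac{t^{-\beta}\dd t}{(1+t/2)^2}=8\cdot4^d\alpha^2\big(\Gamma(1+\beta)\Gamma(1-\beta)\big)^2 .
\end{align*}
As $\Gamma\le1$ on $[1,2]$, we have $\Gamma(1+\beta)\Gamma(1-\beta)\le1/(1-\beta)=d/2$. Therefore $T\le2\cdot4^d\alpha^2d^2=1/2$.
\end{proof}

\end{document}
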